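\documentclass{amsart}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\msc}{m_{\rm sc}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Phonon Bands]{Semicircle Law and Level Statistics for the Phonon Bands of a Random Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the low eigenvalues of a discrete elliptic operator in divergence form with i.i.d.\ coefficients, on a large torus of dimension two or three. By homogenization these eigenvalues gather into bands around the multiple eigenvalues of the Laplacian. Bouchbinder and Lerner predicted that the broadening of a band is governed by Wigner's semicircle law. We prove this for every fixed, non-constant, uniformly elliptic distribution of the coefficients, and identify the width of the band. We also prove that the eigenvalues inside a band have the local statistics of the Gaussian orthogonal ensemble.
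\end{abstract}

\maketitle

\section{Introduction.}
Let $d=2$ or $3$, and let $\T_L=(\Z/L\Z)^d$ be the torus with $N=L^d$ sites. A bond $b=(x,i)$ joins the sites $x$ and $x+\mathbf e_i$. We attach to the bonds i.i.d.\ variables $a(b)$ on a probability space $(\Omega,\mathcal F,P)$, and write $\langle\,\cdot\,\rangle$ for expectation. Their distribution does not depend on $L$, is not a point mass, and is supported in $[\lambda,1]$ for some $\lambda>0$. We are interested in the eigenvalues $0=E_1\le E_2\le\cdots$ of
\begin{equation}\label{A1}
H=\na^*a\na,\qquad \na u(x,i)=\na_iu(x)=u(x+\mathbf e_i)-u(x).
\end{equation}
This is the random conductance Laplacian, or the dynamical matrix of a scalar lattice of random springs.

The effective conductivity of the torus is the symmetric random matrix $A_L$ given by
\[
p\cdot A_Lp=\min_{\phi}\frac1N\sum_{x,i}a(x,i)\,[p_i+\na_i\phi(x)]^2,\qquad p\in\R^d .
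\]
By \cite{gno} and Theorem 2 of \cite{dgo} there are a number $\bar a\in[\lambda,1]$ and a nonnegative operator $\cQ$ on symmetric $d\times d$ matrices such that
\begin{equation}\label{B1}
|\langle A_L\rangle-\bar aI_d|\le CL^{-d}\log^dL,\qquad |N\,{\rm Cov}(A_L)-\cQ|\le CL^{-d/2}\log^{d/2}L .
\end{equation}
We set $\sigma^2=d^{-2}\Tr\cQ=d^{-2}\lim_{L\to\infty}N\sum_{i,j}{\rm Var}(A_{L,ij})$. This number is positive.

For an integer $m\ge1$ put
\[
S=S_m=\{k\in\Z^d:|k|^2=m\},\quad r=|S|,\quad n=|\{k\in\Z^d:|k|^2<m\}|,\quad \om=\frac{2\pi\sqrt m}L .
\]
The homogenized operator $-\bar a\Delta$ on the continuum torus has the eigenvalue $\bar a\om^2$ with multiplicity $r$. We call $E_{n+1},\dots,E_{n+r}$ the $m$th \emph{band}, and rescale it by writing
\begin{equation}\label{C1}
E_{n+j}=\om^2\left[\bar a+\sigma\sqrt{r/N}\ \theta_j\right],\qquad 1\le j\le r .
\end{equation}

Homogenization of eigenvalues with fixed index is classical, see \cite{bd}. Biskup, Fukushima and K\"onig \cite{bfk} suggested that their fluctuations are Gaussian, and Duerinckx \cite{du} proved a central limit theorem of this kind in a continuum setting. Bands of large multiplicity were considered by Bouchbinder and Lerner \cite{bl}. They used first order perturbation theory about a homogeneous lattice, and applied Wigner's law to the resulting $r\times r$ matrix. They predicted that the frequencies in a band spread over an interval of length proportional to $\om\sqrt{r/N}$, and confirmed this numerically for spring networks and glasses.

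There are two obstacles to a proof. At fixed disorder $H$ is not a small perturbation of a constant coefficient operator. In addition, the entries of the $r\times r$ matrix are not independent. Our first theorem establishes the prediction for (\ref{A1}). Let $\rho_{\rm sc}(\theta)=(2\pi)^{-1}\sqrt{(4-\theta^2)_+}$.

\begin{theorem}\label{T1}
Let $0<\ve<1/2$. Suppose that $m=m(L)$ satisfies $r\to\infty$ as $L\to\infty$, and
\begin{equation}\label{D1}
\om^2\le L^{-\ve}\sqrt{r/N}.
\end{equation}
Then $r^{-1}\sum_j\del_{\theta_j}$ converges weakly in probability to $\rho_{\rm sc}(\theta)\,d\theta$. Furthermore $\theta_1\to-2$ and $\theta_r\to2$ in probability.
\end{theorem}

Thus the frequencies $\sqrt{E_{n+j}}$ fill an interval of length $[2+o(1)]\,\sigma\om\sqrt{r/\bar aN}$. Up to the value of $\ve$, condition (\ref{D1}) reads $m\le L^{1-\ve}$ if $d=2$, and $m\le L^{2/3-\ve}$ if $d=3$ and $m\not\equiv0,4,7 \bmod 8$. In both dimensions the theorem covers all but a vanishing fraction of the lowest $L^{1-\ve}$ eigenvalues. For $d=2$ this is because the sums of two squares have density zero.

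One expects that extended states of a real random operator have the level statistics of the Gaussian orthogonal ensemble (GOE). Valk\'o and Vir\'ag \cite{vv} proved this for Schr\"odinger operators with vanishing disorder on certain long boxes. Yang and Yin \cite{yy} recently proved it for the Anderson model on $\T_L$ with $d\ge3$, at bulk energies, when the disorder strength lies between $L^{-1/2+\ve}$ and $L^{-\ve}$. Our second theorem gives these statistics inside a single band. Let ${\rm Sine}_1$ be the bulk limit of the GOE eigenvalue process, with intensity one.

\begin{theorem}\label{T2}
Let $0<\ve<1/2$ and $|\theta|<2$. Suppose that $r\to\infty$ and
\begin{equation}\label{E1}
\om^2\le L^{-\ve}/\sqrt{rN}.
\end{equation}
Then the point process $\{r\rho_{\rm sc}(\theta)(\theta_j-\theta):1\le j\le r\}$ converges in distribution to ${\rm Sine}_1$.
\end{theorem}

For $d=2$ condition (\ref{E1}) again reads $m\le L^{1-\ve}$. For $d=3$ it holds when $m\le L^{2/5-\ve}$.

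\begin{remark}
Condition (\ref{D1}) says that the width of the band exceeds $\om^4$. This is the order of the splitting caused by lattice dispersion, even for constant coefficients. We therefore expect (\ref{D1}) to be generically sharp up to the factor $L^{-\ve}$, but we do not prove this. We do not know the local statistics for $d=3$ and $L^{2/5}\le m\le L^{2/3}$. Both theorems use the multiplicities of the cubic torus, and say nothing about energies which stay fixed as $L\to\infty$.
\end{remark}

The proofs work with the resolvent of $H$ at $-\bar a\om^2$. As in \cite{cf}, its average is treated as a Fourier multiplier. Its fluctuations are controlled by a Poincar\'e inequality, following Naddaf and Spencer \cite{ns}. We use the matrix form of this inequality from \cite{pmt}; matrix concentration was applied to random Schr\"odinger operators in \cite{bdh}. In \S2--\S4 we reduce the band to a Gaussian matrix built from the white noise of \cite{dgo}. In \S5 we show that this noise is non-degenerate in every direction, including shear.

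The Gaussian matrix is studied in \S6 by the three step method of \cite{esy}. Its entries satisfy exact linear relations, so it contains no independent GOE summand. For $d=3$ correlations arise from all rectangles inscribed in $S$. We remove their effect by proving a cancellation in quartic sums of eigenvectors. A cancellation of a different kind plays the same role in \cite{xyyy}.

\section{Homogenization of the Resolvent}
In \S2--\S4 we assume (\ref{D1}). We write $X\prec Y$, or $X=O_\prec(Y)$, if
\[
P(|X|>L^\del Y)\le C_{\del,p}L^{-p}\qquad\text{for all }\del,p>0 .
\]
When such an inequality involves arbitrary functions, the exceptional event does not depend on them. All our variables are Gaussian or bounded by a power of $L$, so $\prec$ bounds pass to moments. The classical bound $|S_j|\le C_\del j^{(d-2)/2+\del}$ and (\ref{D1}) give $m\le L^{1-\ve/2}$ if $d=2$, and $m\le L^{2/3}$ if $d=3$. Hence for large $L$,
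\begin{equation}\label{A2}
N^{-1/2}\le\om\le L^{-1/2},\qquad \om\sqrt m\le L^{-\ve/3},\qquad mr/N\prec\om^2 .
\end{equation}

A superscript $b$ indicates that $a(b)$ has been replaced by an independent copy $a'(b)$. Theorem 4.2 of \cite{pmt} applies to any Hermitian matrix valued function $M$ of independent variables. It gives for integers $p\ge1$
\begin{equation}\label{B2}
\langle\Tr(M-\langle M\rangle)^{2p}\rangle\le(4p)^p\langle\Tr \mathcal V^p\rangle,\qquad \mathcal V=\frac12\sum_b\langle(M^b-M)^2\,|\,a\rangle .
\end{equation}
In dimension at most $2N$, therefore, $\|\mathcal V\|\prec s^2$ implies $\|M-\langle M\rangle\|\prec s$. Non-Hermitian matrices are treated by applying this to $\left(\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\right)$.

Put $\mu=\bar a\om^2$ and
\[
K=\mu(H+\mu)^{-1},\qquad K_0=\mu(\bar a\na^*\na+\mu)^{-1},\qquad v_b=K\na^*\del_b .
\]
Let $\phi_j$ be the mean zero minimizer in the definition of $A_L$ for $p=\mathbf e_j$. Define $\Psi(b)\in\R^d$ by $\Psi_j(x,i)=\del_{ij}+\na_i\phi_j(x)$. The flux $q_{ij}(x)=a(x,i)\Psi_j(x,i)$ satisfies $\sum_i\na_i^*q_{ij}=0$ and has spatial mean $A_{L,ij}$. The operator $\Gamma=\na H^{-1}\na^*$ has norm at most $1/\lambda$. For $\nu\ge0$ set
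\[
\gamma_\nu(b)=(\del_b,\na(H+\nu)^{-1}\na^*\del_b),\qquad t_\nu(b)=\frac{a'(b)-a(b)}{1+[a'(b)-a(b)]\gamma_\nu(b)} .
\]
Since $0\le\gamma_\nu(b)\le1/a(b)$, the denominator is at least $\lambda$. The formula for a rank one perturbation gives
\begin{equation}\label{C2}
\begin{gathered}
K^b-K=-\mu^{-1}t_\mu(b)v_bv_b^*,\qquad \Psi^b-\Psi=-t_0(b)\Gamma(\cdot,b)\Psi(b),\\
A_L^b-A_L=N^{-1}t_0(b)\Psi(b)\Psi(b)^* .
\end{gathered}
\end{equation}

\begin{lem}\label{L21}
Let $b=(x,i)$, $1\le\rho\le L/4$ and $B_\rho=\{y:|y-x|_\infty\le\rho\}$. If $Hu=f+\na^*h$ on $B_\rho$, then
\begin{equation}\label{D2}
|\na u(b)|\prec\Big[\rho^{-d}\sum_{B_\rho}|\na u|^2\Big]^{1/2}+\sum_{y\in B_\rho}\frac{|f(y)|}{(1+|y-x|)^{d-1}}+\|h\|_\infty .
\end{equation}
If $Hu=0$ on $B_\rho$, then $|\na u(b)|\prec\rho^{-1}\sup_{B_\rho}|u|$.
\end{lem}
\begin{proof}
We may assume $\rho\ge4$. Extend the conductances of $B_\rho$ to an i.i.d.\ field on $\Z^d$. Let $g$ be the gradient at $b$ of the corresponding Green's function, so that $Hg=\na^*\del_b$ on $\Z^d$. Theorem 1 of Marahrens and Otto \cite{mo} states that $(1+|y-x|)^{d-1}|g(y)|$ and $(1+|y-x|)^d|\na g(y)|$ have moments of every order bounded uniformly in $y$. Hence they are $\prec1$.

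Let $\chi$ be supported in $B_{\rho-1}$, equal to $1$ on $B_{\rho/2}$, and satisfy $|\na\chi|\le C/\rho$. Test the equation for $g$ with $\chi u$ and the equation for $u$ with $\chi g$. Subtracting, we get
\[
\na u(b)=\sum f\chi g+\sum h\na(\chi g)+\sum a\na\chi\,[\bar u\na g-\bar g\na u],
\]
where the bar denotes the average over the two ends of a bond. We may subtract from $u$ its mean on $B_\rho$, and then (\ref{D2}) follows from the Poincar\'e inequality. The last assertion follows from (\ref{D2}) on $B_{\rho/2}$ and Caccioppoli's inequality.
\end{proof}

\begin{lem}\label{L22}
If $(H+\mu)w=f+\na^*h$ on $\T_L$, then
\begin{equation}\label{E2}
\om\|w\|_2+\|\na w\|_2\le C[\om^{-1}\|f\|_2+\|h\|_2],\qquad \|\na w\|_\infty\prec\om^{-1}\|f\|_\infty+\|h\|_\infty .
\end{equation}
If $h=0$, then $\|\na w\|_\infty\prec\|f\|_2$.
\end{lem}
\begin{proof}
The first inequality is the energy estimate. The last assertion follows from it, from (\ref{D2}) with $\rho=1/\om$ and source $f-\mu w$, and from the Schwarz inequality.

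Let $M=\om^{-1}\|f\|_\infty+\|h\|_\infty$. The energy estimate with weight $\exp[-c\om\,{\rm dist}(\cdot,x)]$ and $c$ small gives $\sum_{B_{1/\om}}(|\na w|^2+\om^2|w|^2)\le C\om^{-d}M^2$. For $\rho=L^{-\del}/\om$ this implies
\[
\sup_{B_\rho}|w|\le CL^{d\del/2}M/\om+C\rho\|\na w\|_\infty .
\]
We apply (\ref{D2}) with this $\rho$, on the event where it holds with constant $L^\del$ at every bond. We obtain $\|\na w\|_\infty\le CL^{3\del}M+CL^{-\del}\|\na w\|_\infty$, and the last term can be absorbed.
\end{proof}

Define the vector fields $\chi_{ij}=\na(\na^*\na)^{-1}[q_{ij}(\cdot-\mathbf e_i)-A_{L,ij}]$. The following bounds are standard, see \cite{gno}.

\begin{lem}\label{L23}
One has $\|\Psi\|_\infty+\|\phi\|_\infty+\|\chi_{ij}\|_\infty\prec1$ and $|A_L-\bar aI_d|\prec N^{-1/2}$.
\end{lem}
\begin{proof}
The bound on $\Psi$ follows from (\ref{D2}) with $\rho=L/4$ and the energy estimate. Let $h$ be a deterministic function on bonds. By (\ref{C2}), resampling $a(b)$ changes $\sum h\Psi$ by $-t_0(b)\Psi(b)\Gamma h(b)$. It changes $\sum ha\Psi$ by $t_0(b)\Psi(b)[h-\Gamma(ah)](b)$. By (\ref{B2}) both sums differ from their expectations by $O_\prec(\|h\|_2)$.

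The values of $\phi$ and $\chi_{ij}$ are centered sums of this type with $\|h\|_2^2\le C\log L$. The entries of $A_L$ are such sums with $\|h\|_2^2=1/N$, and their expectation is given by (\ref{B1}).
\end{proof}

For $l\in\Z^d\cap(-L/2,L/2]^d$ let $\psi_l(x)=N^{-1/2}e^{2\pi il\cdot x/L}$. Fix $C_0=3/\sqrt\lambda$, and let $\mathcal L$ be the span of the $\psi_l$ with $|l|\le C_0\sqrt m$. By translation invariance $\langle K\rangle\psi_l=\bar K(l)\psi_l$ for some numbers $\bar K(l)$.

\begin{proposition}\label{P21}
For $f\in\mathcal L$ define $\mathcal Rf(x,i)=\na_iKf(x)-\sum_j\Psi_j(x,i)\na_jK_0f(x)$. Then for $|l|\le C_0\sqrt m$,
\begin{gather}
\|\mathcal Rf\|_2\prec\om^2\|f\|_2,\qquad \|\mathcal R\psi_l\|_\infty\prec\om^2N^{-1/2},\label{F2}\\
\bar K(l)=\frac m{m+|l|^2}+O_\prec(\om^2).\label{G2}
\end{gather}
\end{proposition}
\begin{proof}
We sum over repeated indices. Let $u=K_0f$ and $v=u+\phi_j\na_ju$, so that
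\begin{equation}\label{H2}
\na_iv(x)=\Psi_j(x,i)\na_ju(x)+\phi_j(x+\mathbf e_i)\na_i\na_ju(x)\qquad(\text{no sum on }i).
\end{equation}
Put $U_{ij}=\na_i^*\na_ju$. From $\na_i^*(FG)=(\na_i^*F)G+F(\cdot-\mathbf e_i)\na_i^*G$ we have
\begin{multline*}
\na_i^*(q_{ij}\na_ju)=q_{ij}(\cdot-\mathbf e_i)U_{ij}\\
=\bar a\na^*\na u+(A_L-\bar aI_d)_{ij}U_{ij}+\na^*(\chi_{ij}U_{ij})-\chi_{ij}(\cdot-\mathbf e_s,s)\na_s^*U_{ij}.
\end{multline*}
On $\mathcal L$ each difference operator gains a factor $C\om$. By Lemma \ref{L23} and (\ref{A2}), the function $w=Kf-v$ therefore satisfies $(H+\mu)w=f'+\na^*h'$ with
\[
\|f'\|_p\prec\om^3\|f\|_p,\qquad \|h'\|_p\prec\om^2\|f\|_p .
\]
This holds for $p=2$, and also for $p=\infty$ when $f=\psi_l$. Now (\ref{F2}) follows from (\ref{E2}) and (\ref{H2}).

Let $f=\psi_l$, and write $u=c\psi_l$, $\na_ju=\epsilon_ju$. Then
\[
\mu(f,Kf)-2\mu\Re(f,v)+(v,[H+\mu]v)=(w,[H+\mu]w)\prec\om^4 .
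\]
Since $\phi$ has mean zero, $(f,v)=c$ and $\|v\|_2^2=c^2+O_\prec(\om^2)$. When $(v,Hv)$ is computed from (\ref{H2}), the cross terms are real multiples of $\Re(\bar\epsilon_j\epsilon_i\epsilon_s)$. This is $O(\om^4)$, because each $\epsilon_j$ is purely imaginary up to $O(\om^2)$. Hence $(v,Hv)=c^2\bar\epsilon\cdot A_L\epsilon+O_\prec(\om^4)$.

We take expectations, using (\ref{B1}) and $c=\mu/(\mu+\bar a|\epsilon|^2)$. This gives $\bar K(l)=c+O_\prec(\om^2)$. Finally $c=m/(m+|l|^2)+O(\om^2)$.
\end{proof}

\section{Reduction to a Single Band}
In this section we show that the band is determined by an $r\times r$ block of $\tilde K=K-\langle K\rangle$. Let $\Pi$ be the projection onto the span of the $\psi_k$ with $k\in S$. Let $\cE$ be the $r$ dimensional space of real functions in its range. We write $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm.

\begin{lem}\label{L31}
Let $J,J'$ be deterministic self-adjoint Fourier multipliers with range in $\mathcal L$. Then
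\begin{gather*}
\|J\tilde KJ'\|\prec N^{-1/2}\big[\|J\|_{\rm HS}\|J'\|+\|J\|\,\|J'\|_{\rm HS}\big],\\
\|\tilde KJ\|\prec N^{-1/2}\|J\|_{\rm HS}+\om\|J\| .
\end{gather*}
\end{lem}
\begin{proof}
We have $\sum_bv_bv_b^*=K\na^*\na K\le\mu/\lambda$. By (\ref{C2}), for any self-adjoint $J,J'$ the matrix $\mathcal V$ associated with $JKJ'$ satisfies
\[
\|\mathcal V\|\le C\mu^{-1}\max_b\big[\|J'\|^2\|Jv_b\|_2^2+\|J\|^2\|J'v_b\|_2^2\big].
\]
Now $(v_b,f)=\na Kf(b)$. Hence (\ref{F2}) and Lemma \ref{L23} give $\|Jv_b\|_2\prec\om N^{-1/2}\|J\|_{\rm HS}$ when $J$ has range in $\mathcal L$. The last assertion of Lemma \ref{L22} gives $\|v_b\|_2\prec\om^2$. Both inequalities follow from (\ref{B2}).
\end{proof}

\begin{proposition}\label{P31}
Let $\nu_1\le\cdots\le\nu_r$ be the eigenvalues of $Z=-4\bar a\,\Pi\tilde K\Pi$ on $\cE$. Then
\[
\max_j|E_{n+j}-\om^2(\bar a+\nu_j)|\prec\om^4 .
\]
\end{proposition}
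\begin{proof}
Let $\Pi'$ be the projection orthogonal to $\mathcal L$. Since $K\le\mu(\lambda\na^*\na+\mu)^{-1}$, our choice of $C_0$ gives $\Pi'K\Pi'\le1/4$. Let $J$ have symbol $(m/\big||l|^2-m\big|)^{1/2}$ for $|l|\le C_0\sqrt m$, $l\notin S$, and zero otherwise. Then $\|J\|\le\sqrt m$. Summing over spheres gives $\|J\|_{\rm HS}^2\prec m^{d/2}\le N\om^2$. From Lemma \ref{L31} and (\ref{A2}) we obtain
\begin{equation}\label{A3}
\|J\tilde KJ\|+\|\tilde KJ\|\prec\om\sqrt m,\quad \|J\tilde K\Pi\|+\|\tilde K\Pi\|\prec\om,\quad \|Z\|\prec\sqrt{r/N}\prec\om/\sqrt m .
\end{equation}

The operator $U=J+\Pi'$ is invertible on the range of $1-\Pi$. For real $s$ with $|s-1/2|\le c/m$ we write
\[
U(K-s)U=\big[J(\langle K\rangle-s)J+\Pi'(K-s)\Pi'\big]+\big[J\tilde KJ+J\tilde K\Pi'+\Pi'\tilde KJ\big].
\]
Let $c$ be small. By (\ref{G2}) and $m\om^2\le L^{-2\ve/3}$, the first bracket has a uniformly bounded inverse on the range of $1-\Pi$, and exactly $n$ positive eigenvalues. The second bracket is $O_\prec(L^{-\ve/3})$. Hence, outside an event of negligible probability, $U(K-s)U$ has these two properties for all such $s$.

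By the Schur complement formula, the number of eigenvalues of $K$ above $s$ is then $n$ plus the number of positive eigenvalues on $\cE$ of
\[
\Pi K\Pi-s-\Pi\tilde KU[U(K-s)U]^{-1}U\tilde K\Pi=\frac12-s-\frac Z{4\bar a}+O_\prec(\om^2).
\]
Here we used (\ref{G2}) and (\ref{A3}). Since $m(\|Z\|+\om^2)\prec L^{-\ve/3}$, the allowed range of $s$ suffices to conclude that
\[
\frac\mu{E_{n+j}+\mu}=\frac12-\frac{\nu_j}{4\bar a}+O_\prec(\om^2).
\]
The result follows because $\nu_j^2\prec\om^2$.
\end{proof}

\section{Gaussian Approximation}
In this section we prove Theorems \ref{T1} and \ref{T2} under two hypotheses, which are verified in \S5 and \S6. The first is the following.

\begin{hypothesis}\label{Hy1}
The operator $\cQ$ is positive definite on symmetric $d\times d$ matrices.
\end{hypothesis}

Let $\pa_j$ be the Fourier multiplier $2\pi il_j/L$. Define $F_x:\R^d\to\cE$ by $F_x^*f=\om^{-1}\pa f(x)$. Then $\sum_xF_xF_x^*=1$ and $\|F_x\|^2\le r/N$. To a field $\zeta$ of symmetric $d\times d$ matrices we associate the operator $T(\zeta)=\sum_xF_x\zeta_xF_x^*$. With $\hat k=k/|k|$, its matrix elements are
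\begin{equation}\label{A4}
(\psi_k,T(\zeta)\psi_l)=\frac1N\sum_xe^{-2\pi i(k-l)\cdot x/L}\ \hat k\cdot\zeta_x\hat l,\qquad k,l\in S .
\end{equation}
Let $g_x$, $x\in\T_L$, be independent standard Gaussian vectors in the space of symmetric matrices. We put
\[
X=\sigma^{-1}\sqrt{N/r}\ T(\cQ^{1/2}g).
\]

\begin{hypothesis}\label{Hy2}
As $r\to\infty$ the eigenvalues of $X$ satisfy the conclusions of Theorems \ref{T1} and \ref{T2}.
\end{hypothesis}

Let $R=\lfloor L^{1/5}\rfloor$, so that $R\om\le1/R$. The conductances $a(x,i)$ with $x$ in the cube $Q_y=y+\{0,\dots,R-1\}^d$ define an environment on $\T_R$. We denote the quantities attached to it by $A^{(y)},\phi^{(y)},\Psi^{(y)},\gamma_0^{(y)},t_0^{(y)}$. Put $\zeta_y=A^{(y)}-\langle A^{(y)}\rangle$. By Lemma \ref{L23} on $\T_R$ we have $|\zeta_y|\prec R^{-d/2}$.

\begin{lem}\label{L41}
One has
\[
\|Z-T(\zeta)\|\prec R^{-1}\sqrt{r/N},\qquad \Big|N(A_L-\langle A_L\rangle)-\sum_y\zeta_y\Big|\prec R^{-1}\sqrt N .
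\]
\end{lem}
\begin{proof}
Let $b=(x,i)$ with $x\in Q_y$, and let $\rho$ be the distance from $x$ to the complement of $Q_y$. We claim that for $\nu=0$ and $\nu=\mu$,
\begin{equation}\label{B4}
|\Psi(b)-\Psi^{(y)}(b)|+|\gamma_\nu(b)-\gamma_0^{(y)}(b)|\prec1/\rho .
\end{equation}
For bounded $\rho$ this is trivial. Otherwise $\phi-\phi^{(y)}$ is $H$-harmonic on a cube of radius $c\rho$ about $x$, and the first bound follows from Lemmas \ref{L21} and \ref{L23}. For the second let $w=(H+\nu)^{-1}\na^*\del_b$, and let $w^{(y)}$ be the corresponding function on $\T_R$ with zero mass. On the same cube $H(w-w^{(y)})=-\nu w$. Both gradients are bounded in $\ell^2$, and $\nu\|w\|_2\le C\om$. So (\ref{D2}) gives the bound $\rho^{-d/2}+\om$, and (\ref{B4}) follows.

Put $M_{b,y}=t_0^{(y)}(b)\Psi^{(y)}(b)\Psi^{(y)}(b)^*$. Averaging (\ref{B4}) over $y$ gives, uniformly in $a'(b)$,
\begin{equation}\label{C4}
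R^{-d}\sum_{y:\,x\in Q_y}M_{b,y}=t_\nu(b)\Psi(b)\Psi(b)^*+O_\prec(1/R).
\end{equation}
The second assertion of the lemma follows from (\ref{B2}), (\ref{C2}) and (\ref{C4}) with $\nu=0$.

Put $\alpha_b=2\om^{-1}\Pi v_b$ and $\beta_b=F_x\Psi(b)$. By (\ref{C2}), resampling $a(b)$ changes $Z-T(\zeta)$ by
\begin{multline}\label{D4}
t_\mu(b)[\alpha_b\alpha_b^*-\beta_b\beta_b^*]+F_x\Big[t_\mu(b)\Psi(b)\Psi(b)^*-R^{-d}\sum_yM_{b,y}\Big]F_x^*\\
+R^{-d}\sum_y\big[F_xM_{b,y}F_x^*-F_yM_{b,y}F_y^*\big].
\end{multline}
Consider a family $(p_b)$ of vectors in $\cE$, or of maps $\R^d\to\cE$. We say that it has size $s$ if
\[
\max_b\|p_b\|^2\prec s^2r/N,\qquad \Big\|\sum_bp_bp_b^*\Big\|\prec s^2 .
\]
Suppose $p,p'$ have sizes $s,s'$, and $U_b=p_bM_b{p'_b}^*$ with $\max_b\|M_b\|\prec1$. Since $(U+U^*)^2\le2(UU^*+U^*U)$, we have
\begin{equation}\label{E4}
\Big\|\sum_b(U_b+U_b^*)^2\Big\|\prec(ss')^2r/N .
\end{equation}
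The families $F_x$ and $\beta_b$ have size $1$. For fixed $|z|_\infty\le R$ the family $F_{x+z}-F_x$ has size $R\om$. On $S$ the symbol of $\na_jK_0$ is that of $\pa_j/2$ up to $O(\om^2)$, so by (\ref{F2}) the family $\alpha_b-\beta_b$ has size $\om$.

In view of (\ref{C4}), the expression (\ref{D4}) is thus a bounded sum of averages of terms $U_b+U_b^*$ with $ss'\le1/R$. The first assertion follows from (\ref{E4}), operator convexity of the square, and (\ref{B2}).
\end{proof}

Let $\zeta'$ be the centered Gaussian field with the covariance of $\zeta$. Put
\[
Y=\sigma^{-1}\sqrt{N/r}\ T(\zeta),\qquad Y'=\sigma^{-1}\sqrt{N/r}\ T(\zeta').
\]

\begin{lem}\label{L42}
Assume Hypothesis \ref{Hy1}. Then $Y'$ and $X$ can be coupled so that $\|Y'-X\|\prec1/R$. If $\Phi$ is a function of symmetric operators on $\cE$ whose third derivative with respect to the trace norm is bounded by $\Lambda$, then
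\begin{equation}\label{F4}
|\langle\Phi(Y)\rangle-\langle\Phi(Y')\rangle|\prec\Lambda R^{d/2}r^{3/2}N^{-1/2}.
\end{equation}
\end{lem}
\begin{proof}
Let $\hat C(\xi)$ be the spectral density of $\zeta$. Lemma \ref{L41} and (\ref{B1}) give $\hat C(0)=\cQ+O_\prec(1/R)$. The covariance of $\zeta$ has range $R$ and is $O_\prec(R^{-d})$. Hence the same approximation holds for $\hat C(\xi)$ when $|\xi|\le2\om$. Only these frequencies enter (\ref{A4}).

Take $\zeta'=\hat C^{1/2}g$. Then $T(\zeta')-T(\cQ^{1/2}g)=T(\zeta'')$, where $\zeta''$ is Gaussian with covariance operator at most $s^2$, and $s\prec1/R$. Such a field is distributed as a conditional expectation of $sg$. Also $\|T(g)\|\prec\sqrt{r/N}$ by (\ref{B2}) and (\ref{E4}). The first assertion follows from Jensen's inequality.

Write $Y=\sum_xY_x$, where $Y_x$ is the term containing $\zeta_x$. Its trace norm is $O_\prec(R^{-d/2}\sqrt{r/N})$. Let $\mathcal N_x$ be the set of the $O(R^d)$ points $y$ for which $Q_y$ meets $Q_x$. Take $Y'$ independent of $Y$ and put $Y(s)=\sqrt sY+\sqrt{1-s}\,Y'$. Gaussian integration by parts gives
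\[
\frac d{ds}\langle\Phi(Y(s))\rangle=\frac1{2\sqrt s}\sum_x\langle D\Phi[Y_x]\rangle-\frac12\sum_x\sum_{y\in\mathcal N_x}\langle D^2\Phi\rangle:\langle Y_x\otimes Y_y\rangle .
\]
Expand $D\Phi$ about the point obtained from $Y(s)$ by deleting the $Y_y$ with $y\in\mathcal N_x$. The zeroth order term has expectation zero. In the term $D^2\Phi[Y_x,Y_y]$ delete also the summands indexed by $\mathcal N_y$. The expectation then factorizes, and after restoring the deleted summands it cancels the second sum. The errors total at most $CNR^{2d}\Lambda$ times the third moment of the trace norm of $Y_x$. This is (\ref{F4}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{P31} and Lemma \ref{L41}, the $\theta_j$ differ from the ordered eigenvalues of $Y$ by
\begin{equation}\label{G4}
O_\prec\big(\om^2\sqrt{N/r}+1/R\big).
\end{equation}
By (\ref{D1}) this tends to zero in probability. So does $\|Y'-X\|$. It remains to pass from $Y'$ to $Y$.

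Let $f$ be smooth and constant outside a compact set. Let $\Phi(M)=\chi(\Tr f(M))$, where $\chi$ has three bounded derivatives. By the Fourier inversion and Duhamel formulas, $\Lambda$ is bounded independently of $r$. The right side of (\ref{F4}) then tends to zero, since $r\prec1$ if $d=2$ and $r\prec L^{1/3}$ if $d=3$.

The choice $\chi(y)=e^{iy/r}$ transfers the semicircle law. For the edges take $f\ge0$ equal to $0$ on $[-2-\del,2+\del]$ and to $1$ outside $[-2-2\del,2+2\del]$. Take $0\le\chi\le1$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$. This shows that $P(\|Y\|>2+2\del)\to0$. The opposite bounds on $\theta_1,\theta_r$ follow from the semicircle law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Condition (\ref{E1}) implies (\ref{D1}). With $r\prec m^{(d-2)/2}$ it also implies $r\le L^{-\ve/3}R$ for large $L$. Hence (\ref{G4}) and $\|Y'-X\|$ are $o(1/r)$ in probability, and do not affect the limit of the point process.

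For real $\varphi\in C_c^\infty(\R)$ take $\Phi(M)=\exp[i\Tr\varphi(r(M-\theta))]$, so that $\Lambda\le Cr^3$. The right side of (\ref{F4}) is then $O_\prec(L^{-3/10})$. Thus the characteristic functionals of the point processes of $Y$ and $Y'$ have the same limit.
\end{proof}

\section{Positivity of the Fluctuation Tensor}
Here we verify Hypothesis \ref{Hy1}. The off-diagonal entries of $A_L$ vanish to first order in the disorder, so the argument has to involve the interaction of two bonds.

\begin{proof}[Proof of Hypothesis \ref{Hy1}]
The law of $A_L$ is invariant under conjugation by the symmetries of the cube. Under this action the symmetric matrices split into three inequivalent irreducible subspaces. These consist of the scalar, the traceless diagonal, and the off-diagonal matrices. If $\cQ$ has a kernel, it therefore contains a matrix $M$ whose quadratic form is $|\xi|^2$, $\xi_1^2-\xi_2^2$ or $\xi_1\xi_2$.

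Let $f_L=N\Tr(MA_L)$, so that ${\rm Var}(f_L)=o(N)$. A finite set $\Sigma$ of bonds has at least $c_\Sigma N$ disjoint translates in $\T_L$. The conditional expectations of $f_L$ on these translates are independent. Hence ${\rm Var}\langle f_L\,|\,a_\Sigma\rangle\to0$. By (\ref{C2}) it follows that for $b\in\Sigma$,
\begin{equation}\label{A5}
\langle\,t_0(b)\,\Psi(b)\cdot M\Psi(b)\ |\ a_\Sigma,a'(b)\,\rangle\to0\quad\text{in }L^2(\Omega).
\end{equation}

We build the tori from concentric cubes of a single i.i.d.\ field on $\Z^d$. It is classical that $\Psi(b)$ and $\gamma_0(b)$ converge to the corresponding quantities on $\Z^d$. The convergence holds in every $L^p(\Omega)$, since the proof of (\ref{B4}) bounds the difference between tori of sides $L\le L'\le2L$ by $O_\prec(1/L)$. From now on $\Psi$ and $\Gamma$ refer to $\Z^d$. The rank one formula defines $\Psi$ for every positive modification of finitely many conductances.

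Let $\Sigma$ increase to the set of all bonds in (\ref{A5}). We have $t_0(b)\ne0$ when $a'(b)\ne a(b)$, and this event has positive probability given $a$. Hence almost surely $\Psi(b)\cdot M\Psi(b)=0$ for every $b$. Since $\langle\Psi_j(x,i)\rangle=\del_{ij}$, the form $|\xi|^2$ is excluded. The other two forms factorize, so there are nonzero $p,p'\in\R^d$ such that almost surely
\begin{equation}\label{B5}
[p\cdot\Psi(b)]\,[p'\cdot\Psi(b)]=0\quad\text{for all bonds }b .
\end{equation}

We claim that (\ref{B5}) persists when finitely many conductances are given arbitrary positive values. Suppose first that (\ref{B5}) holds for two values of one conductance $a(b_0)$, the others being fixed. One factor vanishes at $b_0$, say the second. By (\ref{C2}), $p'\cdot\Psi$ then does not depend on $a(b_0)$, while $p\cdot\Psi$ is affine in $t_0(b_0)$. So (\ref{B5}) holds for all positive values of $a(b_0)$.

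Now let $\Sigma$ be finite. By Fubini's theorem, almost surely there are values $a'(b)\ne a(b)$, $b\in\Sigma$, such that (\ref{B5}) holds for all $2^{|\Sigma|}$ mixtures of $a$ and $a'$. The claim follows by treating one bond at a time.

By ergodicity there are bonds $b,b'$ with $p\cdot\Psi(b)\ne0$ and $p'\cdot\Psi(b')\ne0$. They are distinct by (\ref{B5}). Let $\Sigma$ be a simple cycle through both. Under small changes of $a_\Sigma$ the two inequalities persist, so $p\cdot\Psi(b')$ remains zero. Differentiating in $a(b)$ gives $\Gamma(b',b)=0$. Since $\Gamma(b',b)$ is a rational function of $a_\Sigma$, it vanishes identically.

Give the bonds of $\Sigma\setminus\{b,b'\}$ conductance $s\to\infty$. The gradient field $\Gamma(\cdot,b)$ has energy $\Gamma(b,b)\le1/\lambda$, so it tends to zero on these bonds. Its circulation around $\Sigma$ vanishes, and hence $\Gamma(b,b)\to0$. On the other hand $\Gamma(b,b)\ge|\na u(b)|^2/(u,Hu)$ for every nonzero finitely supported $u$. Let $u$ be the indicator of the sites of one of the two arcs of $\Sigma\setminus\{b,b'\}$. This gives a positive lower bound independent of $s$, which is a contradiction.
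\end{proof}

\section{Spectrum of the Gaussian Matrix}
In this section we verify Hypothesis \ref{Hy2}. The symbol $\prec$ now refers to $r$ in place of $L$. Matrix elements are taken in the basis $\psi_k$, $k\in S$.

There is a number $2\le D\prec1$ such that every $p\ne0$ has at most $D$ representations $p=k-l$ with $k,l\in S$. Indeed $k$ must lie on the hyperplane $2k\cdot p=|p|^2$, so for $d=2$ we may take $D=2$. For $d=3$ we may assume $m$ is not divisible by $4$, since $S_{4m}=2S_m$. A plane then contains $O(m^\del)$ points of $S$, and $r\ge c_\del m^{1/2-\del}$ by Siegel's theorem; see \S2 of \cite{br}.

We call $(k,l)$ and $(-l,-k)$ the \emph{trivial partners} of $(k,l)$. Any other pair $(k',l')$ with $k'-l'=k-l\ne0$ is a \emph{non-trivial partner}. We shall use two facts.
\begin{enumerate}
\item[(a)] For a non-trivial partner the four sets $\{\pm k\},\{\pm l\},\{\pm k'\},\{\pm l'\}$ are distinct.
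\item[(b)] Fix $k$, and consider the triples $(l,k',l')$ for which $(k',l')$ is a partner of $(k,l)$. Each value of $l$, each value of $k'\ne k$, and each value of $l'\ne-k$ occurs at most $D$ times. The values $k'=k$ and $l'=-k$ occur only for trivial partners.
\end{enumerate}
Fact (b) follows from the definition of $D$ and $S=-S$. For (a), note that the vectors $k,l',-l,-k'$ have equal length and sum zero. If two of them are equal or opposite, they form two opposite pairs. Then $k=l$ or the partner is trivial.

By (\ref{A4}) we have $X_{kl}=\sigma^{-1}r^{-1/2}\,\hat k\cdot\Xi_{k-l}\hat l$. Here the $\Xi_p=\overline{\Xi_{-p}}$ are Gaussian with $\langle\Xi_p\otimes\overline{\Xi_{p'}}\rangle=\del_{pp'}\cQ$. Put $s_{kl}=\langle|X_{kl}|^2\rangle$. Cubic symmetry gives $r^{-1}\sum_l\hat l\otimes\hat l=I_d/d$ and $\langle\Xi_0^2\rangle=d\sigma^2I_d$. Together with Hypothesis \ref{Hy1} this yields
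\begin{equation}\label{A6}
c_0/r\le s_{kl}\le C/r,\qquad \sum_ls_{kl}=1 .
\end{equation}
Write $X=B+X^\circ$, where $B$ is the diagonal part. It depends only on $\Xi_0$, so it is independent of $X^\circ$. With probability tending to one $\|B\|\le r^{-1/3}$. We condition on such a $B$.

The law of a centered Hermitian Gaussian matrix $M^\circ$ is determined by $\kappa(kl,k'l')=\langle M^\circ_{kl}M^\circ_{l'k'}\rangle$. For a GOE operator $O$ on $\cE$ this equals $r^{-1}(\del_{kk'}\del_{ll'}+\del_{k,-l'}\del_{l,-k'})$. Let $O,O'$ be independent GOE operators, independent of $X$. Put $\tau=r^{-19/20}$, and for $0\le t\le\tau$ define
\begin{align*}
W_{kl}&=\sqrt{rs_{kl}}\ O_{kl},& X_t&=B+\sqrt{1-t}\,X^\circ+\sqrt t\,W,\\
W'_{kl}&=\sqrt{rs_{kl}-c_0}\ O'_{kl},& V&=B+\sqrt{1-\tau}\,X^\circ+\sqrt\tau\,W'.
\end{align*}
These are real symmetric operators on $\cE$, and $X_\tau$ has the law of $V+\sqrt{c_0\tau}\,O$.

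Let $M=B+M^\circ$ denote $V$ or any $X_t$. Its covariance $\kappa$ is supported on partners, and
\[
|\kappa|\le C/r,\qquad \sum_l|\kappa(kl,kl)-s_{kl}|\le Cr^{-1/3}.
\]
Put $G(z)=(M-z)^{-1}$ and $\eta=\Im z$. Gaussian integration by parts reads
\begin{equation}\label{B6}
\langle M^\circ_{kl}F\rangle=\sum_{k',l'}\kappa(kl,k'l')\langle\pa_{l'k'}F\rangle,\qquad \pa_{l'k'}G_{ij}=-G_{il'}G_{k'j}.
\end{equation}
Let $\msc$ be the Stieltjes transform of $\rho_{\rm sc}$, so that $z+\msc=-1/\msc$ and $|\msc|\le1$. Put $\mathring G=G-\msc$. The next proof follows the high moment method of \cite{hkr}.

\begin{lem}\label{L61}
Let $0<\del<1$. Then $\max_{k,l}|\mathring G_{kl}|\prec r^{-\del/4}$, simultaneously for all $z$ with $|\Re z|\le2-\del$ and $r^{-1+\del}\le\eta\le10$.
\end{lem}
\begin{proof}
We work with $\eta\le\eta_0$, where $\eta_0\ge10$ is a large constant. Suppose that at some $z$ we know $\max|G_{kl}|\prec\Theta$, with $\Theta\ge1$ deterministic. Since $G^*G=\Im G/\eta$, every row and column of $G$ has squared norm $O_\prec(\Theta/\eta)$. Put
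\begin{align*}
P_{kj}&=(M^\circ G)_{kj}+\sum_l\kappa(kl,kl)G_{ll}G_{kj}\\
&=\del_{kj}+\Big[z-B_{kk}+\sum_l\kappa(kl,kl)G_{ll}\Big]G_{kj}.
\end{align*}
In $\langle|P_{kj}|^{2p}\rangle$ we use the first expression for one factor, and apply (\ref{B6}).

When the derivative falls on $G_{lj}$, the partner $(k,l)$ cancels the second term of $P_{kj}$. By (b) the other partners contribute a factor
\[
O_\prec\Big(r^{-1}\Theta\sum_{k'}|G_{k'j}|\Big)\prec\Theta^2(r\eta)^{-1/2}.
\]
Otherwise the derivative falls on another factor $P_{kj}$ or its conjugate. The second expression gives $|\pa_{l'k'}P_{kj}|\prec\Theta|G_{kl'}G_{k'j}|+\Theta^2/r\eta$, and there is a similar bound for the conjugate. For any vectors $f,f',f''$, fact (b) implies
\[
\sum_{l,k',l'}|f_lf'_{k'}f''_{l'}|\le D\|f\|_2\big[\|f'\|_\infty\|f''\|_2+\|f'\|_2\|f''\|_\infty\big].
\]
So these terms contribute a factor $O_\prec(\Theta^3/r\eta)$ in front of $|P_{kj}|^{2p-2}$. By H\"older's inequality we conclude that
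\begin{equation}\label{C6}
\max_{k,j}|P_{kj}|\prec\Theta^2(r\eta)^{-1/2}.
\end{equation}

Let $u_k=\mathring G_{kk}$, and suppose $\|u\|_\infty\le1$. With $s$ denoting the matrix $(s_{kl})$, the formula for $P_{kk}$ gives
\[
\|(1-\msc^2s)u\|_\infty\le C\big[\|u\|_\infty^2+r^{-1/3}+\max|P_{kj}|\big].
\]
By (\ref{A6}), $s$ fixes constants, and contracts vectors of mean zero in the maximum norm by the factor $1-c_0$. Also $|1-\msc^2|\ge c_\del$. Hence $\|u\|_\infty$ obeys the same inequality, with a constant independent of $\eta_0$. If $\|u\|_\infty$ is small, then also $|G_{kj}|\le C|P_{kj}|$ for $k\ne j$.

At $\eta=\eta_0$ we have $\|u\|_\infty\le2/\eta_0$. Suppose $\max|G_{kl}|\prec1$ for $\eta\ge\eta_1$. The function $\eta\max|G_{kl}|$ is nondecreasing in $\eta$, since $|\pa_\eta G_{kl}|\le\max_j|G_{jj}|/\eta$. So we may take $\Theta=r^{\del/8}$ for $\eta\ge\max(r^{-\del/8}\eta_1,r^{-1+\del})$. Then (\ref{C6}) gives $\max|P_{kj}|\prec r^{-\del/4}$, simultaneously in $z$ by a net argument. Continuity in $\eta$ now gives $\max|\mathring G_{kl}|\prec r^{-\del/4}$ in this range. Finitely many such steps prove the lemma.
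\end{proof}

Let $\theta_\alpha,u_\alpha$ now denote the eigenvalues and normalized eigenvectors of $M$. Since $\del$ is arbitrary, the lemma implies that in compact subsets of $(-2,2)$
\begin{equation}\label{D6}
\|u_\alpha\|_\infty^2\prec1/r,\qquad |\{\alpha:|\theta_\alpha-\theta|\le\eta\}|\prec1+r\eta .
\end{equation}

Fix $z$ as in Lemma \ref{L61}. Consider products $\prod_{j=1}^p\mathring G_{k_jl_j}(z_j)$ with $z_j\in\{z,\bar z\}$. We call such a product \emph{unmatched} if for some $k$ exactly one of its $2p$ indices lies in $\{\pm k\}$. The following argument adapts the expansion of unmatched terms in \cite{sx}.

\begin{lem}\label{L62}
For fixed $p$, the expectation of an unmatched product is $O_\prec(1/r)$.
\end{lem}
\begin{proof}
Let $\mathcal A_p$ be the largest modulus of such an expectation. After conjugating if necessary, we may write the product as $G_{kj}\mathcal P$, where $\pm k$ occurs nowhere else. From $(z-B_{kk})G_{kj}=(M^\circ G)_{kj}$ and (\ref{B6}) we have
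\[
(z-B_{kk})\langle G_{kj}\mathcal P\rangle=\sum_{l,k',l'}\kappa(kl,k'l')\big\langle-G_{ll'}G_{k'j}\mathcal P+G_{lj}\,\pa_{l'k'}\mathcal P\big\rangle .
\]
For the partner $(k,l)$ we write $G_{ll}=\msc+\mathring G_{ll}$ in the first term, and move the part containing $\msc$ to the left. The coefficient on the left becomes $-1/\msc+O(r^{-1/3})$.

Let $I$ consist of the indices of $G_{kj}\mathcal P$ and their negatives. Call a triple exceptional if $l\in I$, or if the partner is non-trivial and $k'$ or $l'$ lies in $I$. By (b) there are $O(D)$ exceptional triples. They contribute $O_\prec(1/r)$.

For the other triples every new factor is $\mathring G_{ll}$ or an off-diagonal entry. So each term is a product of $p+1$ entries of $\mathring G$. This product is unmatched. Indeed, for a trivial partner $\pm k$ still occurs exactly once, and for a non-trivial partner $\pm l$ occurs exactly once by (a).

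There are at most $rD$ triples, whence $\mathcal A_p\le C_pD\mathcal A_{p+1}+O_\prec(1/r)$. We iterate this finitely many times, and use $\mathcal A_p\prec r^{-p\del/4}$.
\end{proof}

Let $\Delta(kl,k'l')$ be the covariance of $W$ minus that of $X^\circ$. It is $O(1/r)$. On trivial partners it vanishes unless $l=\pm k$. Put
\[
\Delta_{\alpha\beta\gamma\epsilon}=\sum\Delta(kl,k'l')\ \overline{u_\alpha(k)}\,u_\beta(l)\,\overline{u_\gamma(l')}\,u_\epsilon(k').
\]
Taking absolute values gives only $O_\prec(1/r)$, which is just too weak for our purpose. Fix $|\theta|<2$, and let $\eta_1=r^{-7/8}$ and $\mathcal J=\{\alpha:|\theta_\alpha-\theta|\le\eta_1\}$.

\begin{lem}\label{L63}
One has $\big\langle\max_{\alpha,\beta,\gamma,\epsilon\in\mathcal J}|\Delta_{\alpha\beta\gamma\epsilon}|^2\big\rangle\prec r^{-5/2}$.
\end{lem}
\begin{proof}
By (\ref{D6}) the $O(r)$ terms with $l=\pm k$ contribute $O_\prec(r^{-2})$ to $\Delta_{\alpha\beta\gamma\epsilon}$. Let $\Delta'_{\alpha\beta\gamma\epsilon}$ be the sum over the remaining quadruples $q=(k,l,l',k')$. There are at most $r^2D$ of these.

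The spectral projection onto $\mathcal J$ is at most $2\eta_1\Im G(\theta+i\eta_1)$. We use this in each of the four tensor factors, two of which are transposed. It gives
\[
\sum_{\mathcal J^4}|\Delta'_{\alpha\beta\gamma\epsilon}|^2\le16\eta_1^4\sum_{q,\tilde q}\overline{\Delta(q)}\Delta(\tilde q)\,(\Im G)_{q_1\tilde q_1}(\Im G)_{\tilde q_2q_2}(\Im G)_{q_3\tilde q_3}(\Im G)_{\tilde q_4q_4}.
\]
Suppose $q$ and $\tilde q$ share no entry up to sign. By (a) the product is then a combination of unmatched products, and its expectation is $O_\prec(1/r)$. There are $O(r^3D^2)$ other pairs, and for these the product is $O_\prec(1)$. The expectation of the right side is therefore $O_\prec(\eta_1^4r^{-2}r^3)=O_\prec(r^{-5/2})$.
\end{proof}

\begin{proof}[Proof of Hypothesis \ref{Hy2}]
The semicircle law follows from Lemma \ref{L61} with $M=X$. For the edges we use the following result of Bandeira, Boedihardjo and van Handel \cite{bbv}. Let $M^\circ$ be a centered Hermitian Gaussian $r\times r$ matrix with $\|\langle(M^\circ)^2\rangle\|\le1$, and suppose the covariance matrix of its entries has norm $v^2$. Then
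\[
\langle\|M^\circ\|\rangle\le2+Cv^{1/2}(\log r)^{3/4}.
\]
The matrix $\langle(X^\circ)^2\rangle$ is diagonal with entries at most $1$, and $v^2\le CD/r$. By Gaussian concentration $\|X\|\le2+o(1)$ in probability. This proves the conclusions of Theorem \ref{T1} for $X$.

Next we compare $X$ with $X_\tau$. Let $\varphi\in C_c^\infty(\R)$ be real, $f(x)=\varphi(r(x-\theta))$ and $\Phi=\exp[i\Tr f]$. Gaussian interpolation and second order perturbation theory give
\begin{multline*}
\frac d{dt}\langle\Phi(X_t)\rangle=\frac12\Big\langle\Phi(X_t)\sum_{\alpha,\beta}\Big[-f'(\theta_\alpha)f'(\theta_\beta)\Delta_{\alpha\alpha\beta\beta}\\
+i\,\frac{f'(\theta_\alpha)-f'(\theta_\beta)}{\theta_\alpha-\theta_\beta}\,\Delta_{\alpha\beta\beta\alpha}\Big]\Big\rangle .
\end{multline*}
By symmetry it suffices to consider terms with $\theta_\alpha\in{\rm supp}\,f$. By (\ref{D6}) there are $O_\prec(1)$ such $\alpha$. Both coefficients are then bounded by $Cr/(|\theta_\beta-\theta|+1/r)$, whose sum over $\beta\in\mathcal J$ is $O_\prec(r^2)$. By Lemma \ref{L63} the terms with $\beta\in\mathcal J$ contribute $O_\prec(r^{3/4})$.

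For fixed $\alpha$, the terms with $\beta\notin\mathcal J$ sum to
\begin{equation}\label{E6}
if'(\theta_\alpha)\sum\Delta(kl,k'l')\,\overline{u_\alpha(k)}\,u_\alpha(k')\,U_{ll'},\qquad U=\sum_{\beta\notin\mathcal J}\frac{u_\beta u_\beta^*}{\theta_\alpha-\theta_\beta}.
\end{equation}
Here $\|U\|_{\rm HS}^2\le C\eta_1^{-1}\Im\Tr G(\theta+i\eta_1)\prec r^{15/8}$. Each pair $(k,k')$ and each pair $(l,l')$ occurs $O(D)$ times in the support of $\Delta$. By the Schwarz inequality (\ref{E6}) is therefore $O_\prec(r^{15/16})$. We conclude that
\[
|\langle\Phi(X_\tau)\rangle-\langle\Phi(X)\rangle|\prec\tau r^{15/16}=r^{-1/80}.
\]

It remains to treat $V+\sqrt t\,O$ with $t=c_0\tau$. We use Theorem 2.2 of Landon, Sosoe and Yau \cite{lsy}, in the following form. Let $V$ be a deterministic symmetric matrix with $\|V\|\le r^C$, and put $m_V(z)=r^{-1}\Tr(V-z)^{-1}$. Suppose $c\le\Im m_V\le C$ for $|\Re z-\theta|\le\ell$ and $\eta_*\le\eta\le10$. Suppose also that for some $\del>0$,
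\[
r^{-1+\del}\le\eta_*,\qquad \ell\le r^{-\del},\qquad r^\del\eta_*\le t\le r^{-\del}\ell^2 .
\]
Let $m_t$ be the unique solution in the upper half plane of $m_t(z)=m_V(z+tm_t(z))$, and put $\rho_t=\pi^{-1}\Im m_t(\theta+i0)$. Then the correlation functions of $V+\sqrt t\,O$ at $\theta$, on the scale $1/r\rho_t$, converge against smooth compactly supported functions to those of ${\rm Sine}_1$.

By Lemma \ref{L61}, with probability tending to one our $V$ satisfies these assumptions with $\eta_*=r^{-99/100}$ and $\ell=r^{-1/100}$. Moreover $m_V=\msc+o(1)$ in this region. For $z=\theta+i\eta$ with $0<\eta\le1$, the map $w\mapsto m_V(z+tw)$ thus sends any small fixed disc about $\msc(z)$ into itself when $r$ is large. Its fixed point $m_t(z)$ lies in that disc, so $\rho_t\to\rho_{\rm sc}(\theta)$.

Since ${\rm Sine}_1$ is determined by its correlation functions, the rescaled point process of $X_\tau$ converges to it. By the comparison above, so does that of $X$.
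\end{proof}

\begin{thebibliography}{99}
\bibitem{bbv} A. Bandeira, M. Boedihardjo and R. van Handel, Matrix concentration inequalities and free probability, Invent. Math. 234 (2023).
\bibitem{bfk} M. Biskup, R. Fukushima and W. K\"onig, Eigenvalue fluctuations for lattice Anderson Hamiltonians, SIAM J. Math. Anal. 48 (2016).
\bibitem{bdh} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).
\bibitem{bd} D. Boivin and J. Depauw, Spectral homogenization of reversible random walks on $\Z^d$ in a random environment, Stochastic Process. Appl. 104 (2003).
\bibitem{bl} E. Bouchbinder and E. Lerner, Universal disorder-induced broadening of phonon bands: from disordered lattices to glasses, New J. Phys. 20 (2018), arXiv:1801.05170.
\bibitem{br} J. Bourgain and Z. Rudnick, Restriction of toral eigenfunctions to hypersurfaces and nodal sets, Geom. Funct. Anal. 22 (2012).
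\bibitem{cf} J. Conlon and A. Fahim, Strong convergence to the homogenized limit of parabolic equations with random coefficients, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{du} M. Duerinckx, Eigenvalue fluctuations for random elliptic operators in homogenization regime, arXiv:2104.09416.
\bibitem{dgo} M. Duerinckx, A. Gloria and F. Otto, The structure of fluctuations in stochastic homogenization, Comm. Math. Phys. 377 (2020).
\bibitem{esy} L. Erd\H os, B. Schlein and H.-T. Yau, Universality of random matrices and local relaxation flow, Invent. Math. 185 (2011).
\bibitem{gno} A. Gloria, S. Neukamm and F. Otto, Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics, Invent. Math. 199 (2015).
\bibitem{hkr} Y. He, A. Knowles and R. Rosenthal, Isotropic self-consistent equations for mean-field random matrices, Probab. Theory Related Fields 171 (2018).
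\bibitem{lsy} B. Landon, P. Sosoe and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, Adv. Math. 346 (2019).
\bibitem{mo} D. Marahrens and F. Otto, Annealed estimates on the Green function, Probab. Theory Related Fields 163 (2015).
\bibitem{ns} A. Naddaf and T. Spencer, Estimates on the variance of some homogenization problems, preprint (1998).
\bibitem{pmt} D. Paulin, L. Mackey and J. Tropp, Efron--Stein inequalities for random matrices, Ann. Probab. 44 (2016).
\bibitem{sx} K. Schnelli and Y. Xu, Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices, Comm. Math. Phys. 393 (2022).
\bibitem{vv} B. Valk\'o and B. Vir\'ag, Random Schr\"odinger operators on long boxes, noise explosion and the GOE, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{xyyy} C. Xu, F. Yang, H.-T. Yau and J. Yin, Bulk universality and quantum unique ergodicity for random band matrices in high dimensions, Ann. Probab. 52 (2024).
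\bibitem{yy} F. Yang and J. Yin, Delocalization and bulk universality for finite-volume Anderson models at weak disorder, arXiv:2612.36895.
\end{thebibliography}

\end{document}
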